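\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathsf M}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\mK}{\mathcal K}
\newcommand{\mF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bR}{\mathbf R}
\newcommand{\bD}{\mathbf D}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}[2]{|\!|\!|#1|\!|\!|_{#2}}
\newcommand{\UC}{\operatorname*{UC-lim}}
\newcommand{\dist}{\operatorname{dist}}

\title[An infinite polynomial Szemer\'edi theorem in $\Q$]{An infinite polynomial Szemer\'edi theorem in the rational numbers}
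\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05D10; Secondary: 11B30, 37A15}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_k\in\Q[x]$ vanish at $0$ and differ from $-x$. We prove that every set of positive upper Banach density in $\Q$ contains a translate of an infinite configuration
\[
\{b_i,\ P_1(b_i)+b_j,\ \dots,\ P_k(b_i)+b_j : i<j\}.
\]
The case $k=1$ is due to Ackelsberg. More generally, we determine exactly which finite families of polynomials in $(b_i,b_j)$ have this property. We also obtain configurations with arbitrarily many summands, and we show that the natural extension of the classification to three variables is false. For finite colorings, we treat independent families of polynomials and answer Ackelsberg's question about linear ones.

The proofs rest on an inverse theorem for ergodic means on $\Q$ and a removal lemma for polynomial orbits on adelic nilmanifolds.
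\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinite sumsets in dense sets}

Following the solution of the Erd\H{o}s sumset conjecture \cite{mrr}, Kra, Moreira, Richter, and Robertson \cite{kmrr_FS} proved that for each $m$, a set of integers of positive density has a translate containing all sums of at most $m$ distinct terms of some infinite sequence. Ackelsberg, Jamneshan, and Shalom \cite{ajs} recently identified the countable abelian groups in which this density finite sums theorem holds, and $\Q$ is one of them. Other linear patterns were studied by Hern\'andez \cite{hernandez}. Li and Su \cite{ls} settled a number of further problems from the survey \cite{kmrr_survey}.

\subsection{Polynomial sumsets}

Question 3.16 of \cite{kmrr_survey} asks for an infinite form of the polynomial Szemer\'edi theorem \cite{bl}, with configurations $P_\ell(b_i)+b_j$ for several polynomials $P_\ell$ vanishing at $0$. In the integers this fails already for $b_i^2+b_j$; see \cite{counterexample}. The rational numbers behave better. For $A\subseteq\Q$, let $d^*(A)$ be the supremum of $\limsup_N|A\cap\Phi_N|/|\Phi_N|$ over all F{\o}lner sequences $\Phi$ in $(\Q,+)$. Ackelsberg \cite[Theorem 1.4]{ack} showed that if $d^*(A)>0$ and neither $P(x)$ nor $P(x)+x$ is constant, then $A$ contains a translate of some infinite set $\{b_i,P(b_i)+b_j:i<j\}$. He also proved that for $\deg P\ge2$, every finite coloring of $\Q$ admits a monochromatic set of this shape \cite[Theorem 1.5]{ack}.

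To our knowledge these are the strongest earlier results on nonlinear configurations of this kind in $\Q$. They concern one polynomial, and their proofs use the Kronecker and Abramov factors. Families of polynomials bring in nilpotent structure of arbitrary step.

\subsection{New results}

Throughout, $(b_n)$ denotes an infinite sequence of distinct rational numbers. Our first result gives a positive answer over $\Q$ to the question above.

\begin{theorem}\label{thm:PSz}
Let $P_1,\dots,P_k\in\Q[x]$ satisfy $P_\ell(0)=0$ and $P_\ell\ne-x$. If $A\subseteq\Q$ and $d^*(A)>0$, then there are $t\in\Q$ and $(b_n)$ such that
\[
\{b_i,\ P_1(b_i)+b_j,\ \dots,\ P_k(b_i)+b_j:i<j\}\subseteq A-t.
\]
\end{theorem}

Call a finite family $\mF$ of polynomials $\Psi(x_1,\dots,x_m)$ \emph{good} if, whenever $d^*(A)>0$, there are $t$ and $(b_n)$ with $t+\Psi(b_{i_1},\dots,b_{i_m})\in A$ for all $\Psi\in\mF$ and all $i_1<\dots<i_m$. The number $m$ may depend on $\Psi$. In two variables we can classify the good families, with no assumption on their shape or their constant terms. We may suppose that every member involves the later variable, since a polynomial in $b_i$ alone can be rewritten as one in $b_j$.

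\begin{theorem}\label{thm:class}
Let $F_1,\dots,F_k\in\Q[x,y]\setminus\Q[x]$. The family $\{F_1,\dots,F_k\}$ is good if and only if the following conditions hold.
\begin{enumerate}[(a)]
\item There is $c\ne0$ such that $F_\ell(x,y)=P_\ell(x)+cy$ for every $\ell$, with $P_\ell\in\Q[x]$.
\item None of the polynomials $F_\ell(x,x)$ is constant.
\item If $\phi_1,\dots,\phi_k\in\Q[u]$ and $\sum_\ell\phi_\ell(F_\ell(x,y))=0$, then $\sum_\ell\phi_\ell(u)=0$.
\end{enumerate}
\end{theorem}

Given (a), condition (c) holds whenever the $P_\ell$ have a common complex zero. It also holds for $\{y,P(x)+y\}$ with $P$ nonconstant, which recovers Ackelsberg's theorem. It fails for $\{y,\ x+y,\ 2x+y,\ x^2+1+y\}$, as witnessed by $(\phi_\ell)=(u^2+2u+2,\,-2u^2,\,u^2,\,-2u)$.

We turn to longer sums. An \emph{ordered sum} is either the polynomial $x_1$, called the \emph{root} and denoted by $\circ$, or a polynomial
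\[
\Psi=P_\Psi(x_1)+c_2x_2+\dots+c_mx_m,\qquad m\ge2,\quad c_m=1,\quad P_\Psi\ne0,\quad P_\Psi(0)=0 .
\]
Its \emph{diagonal} is $D_\Psi(x)=\Psi(x,\dots,x)$. If $\Psi\ne\circ$, its \emph{tail} is $\Psi'=c_2x_1+\dots+c_mx_{m-1}$. A finite family of ordered sums is \emph{admissible} if it contains the tails of its members, no diagonal is zero, and the \emph{ratios}
\[
Q_\Psi=\frac{P_\Psi}{c_2+\dots+c_m}\qquad(\Psi\ne\circ)
\]
are pairwise distinct.

\begin{theorem}\label{thm:higher}
Every admissible family is good.
\end{theorem}

This contains Theorem \ref{thm:PSz}. It also combines it with the density finite sums theorem. For instance, let $P_1,\dots,P_k$ be nonlinear, pairwise non-proportional, and zero at $0$. Then for each $m$, a single translate of $A$ contains all the numbers
\[
b_{i_1}+\dots+b_{i_r}\quad\text{and}\quad P_\ell(b_{i_0})+b_{i_1}+\dots+b_{i_r}\qquad(1\le r\le m,\ i_0<\dots<i_r).
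\]

Theorem \ref{thm:class} suggests that the condition on ratios should be superfluous. It is not.

\begin{theorem}\label{thm:RS}
There is a set $A\subseteq\Q$ with $d^*(A)>0$ that contains no translate of any infinite configuration
\[
\{b_k,\ b_k-2b_j,\ b_k-2b_j+2b_i: i<j<k\}.
\]
There is also such a set of positive upper density in $\N$.
\end{theorem}

The diagonals here are $x,-x,x$, and both ratios equal $-2x$. The statement for $\N$ contradicts Theorem 1.2 of the preprint \cite{hernandez} as it is stated there: take $k=1$ and $(w_1,w_2)=(0,0),(-2,0),(-2,2)$. The discrepancy appears to come from \cite[Proposition 5.1]{hernandez}, a seminorm estimate which needs its multipliers to be distinct but is applied when they may coincide. We use no result from that paper.

Our last theorem concerns colorings, where no translation is allowed.

\begin{theorem}\label{thm:color}
\begin{enumerate}[(i)]
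\item If $1,x,P_1,\dots,P_k\in\Q[x]$ are linearly independent, then every finite coloring of $\Q$ admits a monochromatic infinite set $\{b_i,\ P_\ell(b_i)+b_j:i<j,\ \ell\le k\}$.
\item For a single polynomial $P(x)=cx+d$, the same conclusion holds if and only if $c=\pm1$ or $P=0$.
\end{enumerate}
\end{theorem}

The case $k=1$ of (i) is \cite[Theorem 1.5]{ack}. Part (ii) answers \cite[Question 1.6]{ack}, and so completes the classification for one polynomial. For a related classification over $\N$, see \cite{witness}.

\subsection{Overview of the paper}

We choose the $b_n$ one at a time while keeping a certain correlation positive. This is the progressive measure strategy of \cite{kmrr_FS}, which is also followed in \cite{ack}; indexing the construction by tails is as in \cite{hernandez}. The correlation is defined in Section \ref{sec:dyn}. Section \ref{sec:char} reduces each step of the construction to a statement about nilsequences, and Section \ref{sec:removal} proves that statement by a removal lemma, which takes the place of the Szemer\'edi-type theorems used in earlier work.

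The density results are proved in Section \ref{sec:density} and the coloring results in Section \ref{sec:color}. Two technical theorems, on equidistribution and on uniformity seminorms over $\Q$, are deduced from \cite{gt,gtz} in Section \ref{sec:inputs}. Section \ref{sec:examples} contains the counterexamples, and Section \ref{sec:open} records what remains open.

\section{Dynamical reformulation}\label{sec:dyn}

\subsection{Invariant means}

Let $\Omega$ be the Stone--\v Cech compactification of the discrete group $\Q$. We identify bounded functions on $\Q$ with continuous functions on $\Omega$, and subsets of $\Q$ with clopen sets. Put $T^qf=f(\cdot+q)$. Invariant means on $\Q$ are the $T$-invariant Radon probability measures on $\Omega$. We fix an extreme point $\mu$ of this convex set, so that $\mu$ is ergodic, and write $\M_bf(b)=\int f\,d\mu$. If $d^*(A)>0$, the Krein--Milman theorem lets us choose $\mu$ with $\mu(A)>0$.

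If the averages of a bounded function on $\Q^n$ converge to the same limit along all F{\o}lner sequences, we denote the limit by $\UC$. Every invariant mean then takes this value. This applies in particular to the iterated mean $\M_b\M_y$ on $\Q^2$.

\subsection{Nilsequences over $\Q$}

Let $\A=\R\times\A_f$ be the adeles, with $\Q$ embedded diagonally. Let $\fg$ be a finite-dimensional nilpotent Lie algebra over $\Q$. For a commutative $\Q$-algebra $B$, let $G(B)$ be $\fg\otimes B$ with the Baker--Campbell--Hausdorff product. The space $[G]=G(\A)/G(\Q)$ is compact and has a unique $G(\A)$-invariant probability measure $m_G$, which has full support. A subalgebra $\fh$ gives a closed subspace $[H]\subseteq[G]$.

A \emph{polynomial map} is an element $g$ of $\fg\otimes\A[x_1,\dots,x_n]$, regarded as a map from $\Q^n$ to $G(\A)$ or to $[G]$. It is \emph{well-distributed in $[H]$} if $\UC_{\bx}F(g(\bx))=\int F\,dm_H$ for all continuous $F$.

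\begin{theorem}\label{thm:equi}
Let $g$ be a polynomial map. Suppose that for each nonzero Lie algebra homomorphism $\eta:\fg\to\Q$, some nonconstant monomial of $\eta\circ g$ has its coefficient outside $\Q$. Then $g$ is well-distributed in $[G]$.
\end{theorem}

The proof is in Section \ref{sec:inputs}. Fix elements $\alpha_r\in\A$ whose images form a basis of the $\Q$-vector space $\A/\Q$. We call $g$ \emph{normal} if it is a finite sum $\sum_r\alpha_rX_r$ with $X_r\in\fg\otimes\Q[\bx]$ and $X_r(0)=0$. We call it \emph{generating} if, in addition, the values of the $X_r$ generate $\fg$.

\begin{lemma}\label{lem:normal}
\begin{enumerate}[(i)]
\item Every polynomial map $g$ is a product $g(0)\,g_0\,\gamma$, with $g_0$ normal and $\gamma\in\fg\otimes\Q[\bx]$.
\item Let $h=\sum_r\alpha_rY_r$ with $Y_r\in\fg\otimes\Q[\bx]$. Suppose that for each $r$, the affine span of the values of $Y_r$ contains $0$. Then $h$ is well-distributed in $[H]$, where $\fh$ is generated by the values of all the $Y_r$.
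\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $g(0)=0$. Let $(\fg_j)$ be the lower central series, and suppose that $g$ is normal modulo $\fg_j$. Then $g\equiv g_0+\gamma$ modulo $\fg_{j+1}$, with $g_0$ normal, $\gamma\in\fg_j\otimes\Q[\bx]$, and $\gamma(0)=0$. Since $\fg_j$ is central modulo $\fg_{j+1}$, the product $g\gamma^{-1}$ is normal modulo $\fg_{j+1}$. Now induct on $j$.

(ii) Let $\eta:\fh\to\Q$ be a nonzero homomorphism. Some $\eta\circ Y_r$ is nonzero, and it is then nonconstant by the hypothesis on affine spans. The $\alpha_r$ are independent modulo $\Q$, so Theorem \ref{thm:equi} applies to $\fh$.
\end{proof}

A \emph{nilsequence} is a function $F\circ g$ on $\Q$, where $F\in C([G])$ and $g$ is a polynomial map in one variable. Nilsequences form an algebra that is closed under conjugation, translation, and composition with continuous functions. Lemma \ref{lem:normal} has the following consequences.
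\begin{itemize}
\item Finitely many nilsequences can be written as $F_i\circ g$ with one generating $g$. In particular, a nonnegative nilsequence that is not identically zero has positive mean.
\item Every polynomial map has a limiting distribution in the $\UC$ sense.
\item If $g$ is generating and $R\in\Q[\bx]$ is nonconstant, then $g\circ R$ is well-distributed in $[G]$. Indeed, a linear functional that is constant on the values of $X_r\circ R$ is constant, hence zero, on those of $X_r$.
\end{itemize}

\subsection{Polynomial correlations}

Let $\mZ$ be the translation-invariant $\sigma$-algebra on $\Omega$ generated by the nilsequences, and put $f^{\mZ}=\E(f\mid\mZ)$. For a tuple $\bR=(R_1,\dots,R_k)$ of nonconstant polynomials in $\Q[\bx]$ and nilsequences $f_i$, define
\[
\Lambda_{\bR}(f_1,\dots,f_k)=\UC_{\bx}\prod_if_i(R_i(\bx)).
\]
The last consequence above gives, for every $i$,
\begin{equation}\label{eq:L1}
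|\Lambda_{\bR}(f_1,\dots,f_k)|\le\|f_i\|_{L^1(\mu)}\prod_{j\ne i}\|f_j\|_\infty .
\end{equation}
Each bounded $\mZ$-measurable function is an $L^1$ limit of nilsequences with the same bounds. Hence $\Lambda_\bR$ extends to such functions. We extend it to all of $L^\infty(\mu)$ by replacing each $f_i$ with $f_i^{\mZ}$. The resulting multilinear form is nonnegative on nonnegative functions and still satisfies \eqref{eq:L1}.

The following properties hold for nilsequences, and hence for bounded $\mZ$-measurable functions. Equal entries of $\bR$ may be merged by multiplying their functions. Adding $q$ to $R_i$ is the same as applying $T^q$ to $f_i$. For real $f_i$ we have $\Lambda_\bR((f_i))^2\le\Lambda_\bR((f_i^2))$. Finally, if each $R_i(b,y)$ is nonconstant in $y$ for every $b$, then
\begin{equation}\label{eq:fubini}
\Lambda_{(b,\bR(b,y))}(w,f_1,\dots,f_k)=\int w(b)\,\Lambda_{\bR(b,\cdot)}(f_1,\dots,f_k)\,d\mu(b).
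\end{equation}

The density theorems will be deduced from the next statement.

\begin{theorem}\label{thm:dyn}
Let $\mF$ be admissible and let $\bD=(D_\Psi)_{\Psi\in\mF}$. If sets $U_\Psi\subseteq\Q$ satisfy $\Lambda_{\bD}((1_{U_\Psi})_\Psi)>0$, then there is $(b_n)$ with $\Psi(b_{i_1},\dots,b_{i_m})\in U_\Psi$ for all $\Psi\in\mF$ and $i_1<\dots<i_m$.
\end{theorem}

\section{Characteristic factors}\label{sec:char}

Let $S$ be a measure-preserving action of $\Q$ on a probability space $(\Sigma,\sigma)$, not necessarily ergodic. Put $\Delta_hF=\overline F\cdot S^hF$. Let $\sn F1$ be the $L^2$ norm of the projection of $F$ onto the invariant functions, and define
\[
\sn F{s+1}^{2^{s+1}}=\UC_h\sn{\Delta_hF}s^{2^s}.
\]
These limits exist and define an increasing sequence of seminorms on $L^\infty(\sigma)$, which are continuous under bounded $L^1$ convergence; see \cite{hk} and \cite[Appendix A]{btz}. They do not change when $S^q$ is replaced by $S^{\lambda q}$ with $\lambda\ne0$, because dilation preserves F{\o}lner sequences.

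\begin{theorem}\label{thm:inverse}
If $f\in L^\infty(\mu)$ and $f^{\mZ}=0$, then $\sn fs=0$ for every $s$.
\end{theorem}

This is proved in Section \ref{sec:inputs}. We use it together with a weighted form of Bergelson's PET induction \cite{pet}.

\begin{proposition}\label{prop:pet}
Let $Q_0,\dots,Q_k\in\Q[x]$ have degree at most $d$ and pairwise nonconstant differences. There is $s=s(k,d)$ such that, for $w\in L^\infty(\mu)$ and $F_i\in L^\infty(\sigma)$ bounded by $1$, the quantity
\[
I=\left|\int w(b)\left(\int\prod_{i=0}^kS^{Q_i(b)}F_i\,d\sigma\right)d\mu(b)\right|
\]
satisfies $I^{2^s}\le\min(\sn ws,\sn{F_0}s)$. By symmetry, the same holds for every $F_i$.
\end{proposition}

\begin{proof}
By approximation we may take $w$ continuous. For $k=0$ we have $I=|\int w\,d\mu|\,|\int F_0\,d\sigma|$, and $s=1$ works.

Let $k\ge1$. Call $j$ a \emph{pivot} if $\deg(Q_j-Q_0)$ is maximal. Put $A_i=Q_i-Q_j$ for $i\ne j$, so that $A_0$ has the largest degree among the $A_i$. Let $n_e$ be the number of distinct leading terms of degree $e$ among the $A_i$. The \emph{type} of the family is the lexicographically least value of $(n_d,\dots,n_1)$ over all pivots. Fix a pivot attaining it.

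Compose the inner integrand with $S^{-Q_j(b)}$, and use the Cauchy--Schwarz and van der Corput inequalities to remove $F_j$. This gives $I^2\le\M_hI_h$, where $I_h$ has the same form as $I$, with weight $\Delta_hw$ and with polynomials $A_i$ and $A_i(\cdot+h)$ for $i\ne j$. For all but finitely many $h$, two of these polynomials differ by a constant only if they are $A_i$ and $A_i(\cdot+h)$ with $A_i$ linear. Merge such pairs. Let $A_0$ play the role of $Q_0$ in the new family. The function attached to it is $\overline{F_0}$, or $\Delta_{\lambda h}F_0$ if $A_0$ is linear with slope $\lambda$.

The new family has smaller type, unless it has just one member. To see this, suppose first that all the $A_i$ have the same leading term. Then the largest degree of a difference has dropped. Otherwise, choose $A_i$ of least degree among those whose leading term differs from that of $A_0$. It is a pivot of the new family and has least degree overall, say $e$. Subtracting it lowers $n_e$ by one and preserves $n_{e'}$ for $e'>e$.

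The new family has at most $2k$ members, so only finitely many types can occur. By induction on the type, a single $s$ works for all the $I_h$ under consideration. Now $I^{2^{s+1}}\le\M_hI_h^{2^s}$, and H\"older's inequality gives $\M_h\sn{\Delta_{\lambda h}F}s\le\sn F{s+1}^2$ for $\lambda\ne0$. Together with monotonicity of the seminorms, this proves the claim with $s+1$.
\end{proof}

\section{A removal lemma for polynomial orbits}\label{sec:removal}

A \emph{relation} of $\bR=(R_1,\dots,R_k)$ is a tuple of polynomials $\phi_i\in\Q[u]$ with $\sum_i\phi_i(R_i)=0$. The role of such identities in the study of polynomial progressions is developed in \cite{kuca}.

\begin{theorem}\label{thm:removal}
Let $\bR$ and $\bR'$ be $k$-tuples of nonconstant polynomials, possibly in different variables. Suppose that $\bR'(0)=0$ and that every relation of $\bR$ is a relation of $\bR'$. If $f_i\in L^\infty(\mu)$ take values in $[0,1]$, then
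\[
\Lambda_{\bR'}(f_1,\dots,f_k)>0\quad\Longrightarrow\quad\Lambda_{\bR}(f_1,\dots,f_k)>0 .
\]
\end{theorem}

The hypothesis on relations is automatic when $\bR'$ is obtained from $\bR$ by a substitution. The statement is analogous to the arithmetic removal lemma \cite{ksv}. The positivity argument is related to the one for pronilsystems in \cite{bll}.

\begin{proof}
\emph{Step 1: the two orbits.} Let $g=\sum_r\alpha_rX_r$ be generating. Write $g_\bR=(g\circ R_i)_i$, a polynomial map into $G^k$. Put $Y_r=(X_r\circ R_i)_i$ and $Y_r'=(X_r\circ R_i')_i$. An affine equation satisfied by all values of $Y_r$ is a relation of $\bR$, so it is satisfied by all values of $Y_r'$. Thus the affine span of the values of $Y_r$ contains the values of $Y_r'$, and in particular $Y_r'(0)=0$.

Let $\fh\subseteq\fg^k$ be generated by the values of the $Y_r$. By Lemma \ref{lem:normal}(ii), $g_\bR$ is well-distributed in $[H]$. The map $g_{\bR'}$ takes its values in $H(\A)$. Its limiting distribution $\rho$ is therefore a measure on $[H]$, and all $k$ marginals of $\rho$ equal $m_G$.

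\emph{Step 2: a fixed approximation.} We may assume that the $f_i$ are $\mZ$-measurable. Let $\delta=\Lambda_{\bR'}((f_i))$ and $\eps=\delta/(8k)$. Choose $g$ as above and continuous $F_i:[G]\to[0,1]$ with $\|f_i-F_i\circ g\|_{L^1}<\eps$. Let $\nu$ be normalized Haar measure on a compact neighborhood of the identity in $H(\A)$, chosen so small that translation by its elements changes each $F_i$ by less than $\eps$ uniformly. Then
\begin{equation}\label{eq:smooth}
\int F_1\otimes\dots\otimes F_k\,d(\nu*\rho)\ge\delta-2k\eps .
\end{equation}
Since $\nu$ has a bounded, compactly supported density and $[H]$ is compact, there is $C$ with $\nu*\rho\le Cm_H$.

\emph{Step 3: the same constant works for finer approximations.} Let $\phi_i$ be any nilsequences with values in $[0,1]$ and $\|f_i-\phi_i\|_{L^1}<\eps$. Passing to a subalgebra of a product, we can write $\phi_i=F_i^*\circ g^*$, where $g^*$ is generating and $g=\pi\circ g^*$ for a surjective homomorphism $\pi:\fg^*\to\fg$. Define $\fh^*$ and $\rho^*$ as in Step 1. Then $\pi$ maps $\fh^*$ onto $\fh$ and $\rho^*$ to $\rho$. Let $N$ be the kernel of $H^*\to H$.

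Consider the probability measures on $[H^*]$ that project to $\nu*\rho$ and whose $k$ marginals all equal $m_{G^*}$. They form a compact convex set that is invariant under $N(\A)$. The set is nonempty, since it contains $\nu^**\rho^*$, where $\nu^*$ is the image of $\nu$ under a linear section of $\fh^*\to\fh$. The nilpotent group $N(\A)$ is amenable, so it fixes some $\tau$ in this set.

The fibers of $[H^*]\to[H]$ are the $N(\A)$-orbits, and each carries a unique invariant probability measure. Hence $\tau$ and $m_{H^*}$ have the same conditional measures over $[H]$, and so $\tau\le Cm_{H^*}$. By the condition on marginals, replacing $F_i^*$ with $F_i\circ\pi$ changes the integral of $\bigotimes_iF_i^*$ against $\tau$ by at most $2\eps$. Therefore \eqref{eq:smooth} gives
\[
C\Lambda_\bR(\phi_1,\dots,\phi_k)\ge\int F_1^*\otimes\dots\otimes F_k^*\,d\tau\ge\delta-4k\eps=\delta/2 .
\]
Letting $\phi_i\to f_i$ in $L^1$ yields $\Lambda_\bR((f_i))\ge\delta/(2C)$.
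\end{proof}

\section{Proofs of the density theorems}\label{sec:density}

\subsection{Choosing the next term}

Fix an admissible family $\mF$. Given sets $U_\Psi$ and $b\in\Q$, put
\[
U_\Psi^b=U_\Psi\cap\bigcap_{\Theta\in\mF:\ \Theta'=\Psi}\bigl(U_\Theta-P_\Theta(b)\bigr).
\]
Only linear members of $\mF$ are tails, so the sets attached to nonlinear members do not change.

\begin{proposition}\label{prop:step}
If $\Lambda_\bD((1_{U_\Psi}))>0$, then $\Lambda_\bD((1_{U^b_\Psi}))>0$ for infinitely many $b\in U_\circ$.
\end{proposition}

\begin{proof}
Write $f_\Psi=1_{U_\Psi}$. Let $\mathcal L$ be the set of linear members of $\mF$, and write $D_L(y)=\lambda_Ly$ for $L\in\mathcal L$. The formula
\[
\int\bigotimes_{L\in\mathcal L}h_L\,d\sigma=\Lambda_{(D_L)_{L\in\mathcal L}}((h_L))
\]
is nonnegative and finitely additive on products of clopen sets, so it defines a Radon probability measure $\sigma$ on $\Omega^{\mathcal L}$. Each marginal of $\sigma$ is $\mu$, and the formula extends to $h_L\in L^\infty(\mu)$. The substitution $y\mapsto y+q$ shows that $\sigma$ is invariant under $S^q=\prod_LT^{\lambda_Lq}$.

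Inserting the functions $f_\Psi$ with $\Psi\notin\mathcal L$ gives a smaller measure. Thus there is $W\in L^\infty(\sigma)$, with $0\le W\le1$, such that
\[
\Lambda_\bD\bigl((h_L)_{L\in\mathcal L},(f_\Psi)_{\Psi\notin\mathcal L}\bigr)=\int W\cdot\bigotimes_Lh_L\,d\sigma .
\]
Let $p_L$ be the projection of $\Omega^{\mathcal L}$ to the coordinate $L$. Since $Q_\Psi=P_\Psi/\lambda_{\Psi'}$, we get
\begin{equation}\label{eq:J}
J:=\M_b\,f_\circ(b)\Lambda_\bD((1_{U_\Psi^b}))
=\M_b\,f_\circ(b)\int\Bigl(W\cdot\bigotimes_Lf_L\Bigr)\prod_{\Psi\ne\circ}S^{Q_\Psi(b)}(f_\Psi\circ p_{\Psi'})\,d\sigma .
\end{equation}

By admissibility, the polynomials $0$ and $Q_\Psi$ have pairwise nonconstant differences. The seminorms of $h\circ p_L$ for $S$ equal those of $h$ for $T$. By Theorem \ref{thm:inverse} and Proposition \ref{prop:pet}, we may therefore replace the weight $f_\circ$, and each $f_\Psi$ in the last product of \eqref{eq:J}, by its conditional expectation on $\mZ$.

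In coordinate $L$, the function $f_L$ is now multiplied only by $\mZ$-measurable functions. By the definition of $\Lambda_\bD$, it too can be replaced by $f_L^{\mZ}$. Then \eqref{eq:fubini} gives $J=\Lambda_\bR(\mathbf f)$, where
\begin{align*}
\bR(b,y)&=\bigl(b,\ (D_\Psi(y))_{\Psi\in\mF},\ (P_\Psi(b)+\lambda_{\Psi'}y)_{\Psi\ne\circ}\bigr),\\
\mathbf f&=\bigl(f_\circ,\ (f_\Psi)_{\Psi\in\mF},\ (f_\Psi)_{\Psi\ne\circ}\bigr).
\end{align*}
In $\bR'(y)=\bR(y,y)$, each diagonal $D_\Psi$ is listed twice, both times with the function $f_\Psi$. Hence
\[
\Lambda_{\bR'}(\mathbf f)=\Lambda_\bD\bigl(((f_\Psi^{\mZ})^2)_\Psi\bigr)\ge\Lambda_\bD((f_\Psi))^2>0 .
\]
Theorem \ref{thm:removal} gives $J>0$. Finite sets have mean zero, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Put $U_\Psi(0)=U_\Psi$. By Proposition \ref{prop:step}, we can choose distinct $b_n\in U_\circ(n-1)$ successively so that the sets $U_\Psi(n)=U_\Psi(n-1)^{b_n}$ keep $\Lambda_\bD$ positive. These sets decrease with $n$.

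We show by induction on $m$ that $\Psi(b_{i_1},\dots,b_{i_m})\in U_\Psi(i_1-1)$. For the root this is the choice of $b_{i_1}$. Otherwise, the induction hypothesis gives
\[
\Psi'(b_{i_2},\dots,b_{i_m})\in U_{\Psi'}(i_2-1)\subseteq U_{\Psi'}(i_1)\subseteq U_\Psi(i_1-1)-P_\Psi(b_{i_1}).\qedhere
\]
\end{proof}

\subsection{Choosing the shift}

Let $d^*(A)>0$, and take $\mu$ with $\mu(A)>0$. For a tuple $\bR'=(t,\dots,t)$ of any length $k$, we have
\begin{equation}\label{eq:diag}
\Lambda_{\bR'}(1_A,\dots,1_A)=\int(1_A^{\mZ})^k\,d\mu>0 .
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:PSz} and \ref{thm:higher}]
Let $\mF$ be admissible. By \eqref{eq:fubini},
\[
\M_t\,\Lambda_\bD(1_{A-t},\dots,1_{A-t})=\Lambda_\bR(1_A,\dots,1_A),\qquad\bR=(t+D_\Psi(y))_\Psi .
\]
Setting $y=0$ turns $\bR$ into $(t,\dots,t)$. The right side is thus positive by \eqref{eq:diag} and Theorem \ref{thm:removal}. For some $t$, Theorem \ref{thm:dyn} applies with every $U_\Psi$ equal to $A-t$. Theorem \ref{thm:PSz} is the case in which $\mF$ consists of the root and the sums $P_\ell(x_1)+x_2$ with $P_\ell\ne0$.
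\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:class}]
After rescaling $(b_n)$ and discarding repetitions, we may assume that $c=1$ and that the $P_\ell$ are distinct. By (c), no two of them differ by a constant. Let $\Psi_\ell=P_\ell(x_1)-P_\ell(0)+x_2$, interpreted as the root if $P_\ell$ is constant. By (b), these sums together with the root form an admissible family.

Put $U_{\Psi_\ell}=A-t-P_\ell(0)$. If the root is not among the $\Psi_\ell$, put $U_\circ=\Q$. The mean over $t$ of $\Lambda_\bD((1_{U_\Psi}))$ is $\Lambda_\bR(1_A,\dots,1_A)$, where $R_\ell=F_\ell(y,t+y)$. This invertible change of variables preserves relations. So (c) says that every relation of $\bR$ is a relation of $(t,\dots,t)$. The mean is positive by \eqref{eq:diag} and Theorem \ref{thm:removal}, and Theorem \ref{thm:dyn} finishes the proof.
\end{proof}

\section{Proof of the coloring theorem}\label{sec:color}

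\subsection{Independent polynomials}

Let $\mK\subseteq\mZ$ be generated by the characters of $\Q$, and put $f^{\mK}=\E(f\mid\mK)$. With $P_\ell$ as in Theorem \ref{thm:color}(i), put $p_\ell=P_\ell-P_\ell(0)$ and
\[
\bD=\bigl(y,(y+p_\ell(y))_\ell\bigr),\qquad\bR=\bigl(b,\ \bD(y),\ (y+p_\ell(b))_\ell\bigr).
\]
The next lemma is in the spirit of \cite{fk}.

\begin{lemma}\label{lem:kron}
If all the functions in $\mathbf f$ are bounded by $1$, and $f$ is the one attached to $y+p_\ell(b)$, then $|\Lambda_\bR(\mathbf f)|\le\|f^{\mK}\|_{L^2}$.
\end{lemma}

\begin{proof}
By approximation, we may assume that all the functions have the form $F_i\circ g$ with $g=\sum_r\alpha_rX_r$ generating. Write $X_r(u)=\sum_{j\ge1}u^jX_{r,j}$. The map $g_\bR$ is well-distributed in $[H]$, where $\fh$ is generated by the coefficients of the polynomials $Y_r=(X_r\circ R_i)_i$. Let $\iota_\ell$ be the inclusion of $\fg$ as the coordinate belonging to $y+p_\ell(b)$.

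Choose a linear functional $L_\ell$ on $\Q[b]$ with $L_\ell(1)=0$ and $L_\ell(p_{\ell'})=\delta_{\ell\ell'}$. Apply it to the coefficient of $y^{j-1}$ in $Y_r$. For $j\ge2$, the resulting element of $\fh$ is $j\,\iota_\ell X_{r,j}$ plus a linear combination of the $\iota_{\ell'}X_{r,e}$ with $e>j$. By downward induction, $\iota_\ell X_{r,j}\in\fh$ for all $\ell$ and all $j\ge2$.

Taking $j=1$ now shows that $\fh$ contains $\iota_\ell X_{r,1}$ plus an element supported on the first coordinate. The bracket of this with the coefficient of $b^0y^1$ in $Y_{r'}$ is $\iota_\ell[X_{r,1},X_{r',1}]$.

Since $\fh$ projects onto each coordinate, $\mathfrak n=\{X:\iota_\ell X\in\fh\}$ is an ideal. We have shown that $\fg/\mathfrak n$ is abelian and that $g$ is linear modulo $\mathfrak n$. Write $f=F\circ g$, and let $F'$ be the average of $F$ over $N(\A)$-orbits. Replacing $f$ by $f'=F'\circ g$ does not change $\Lambda_\bR$. Moreover $f'$ is $\mK$-measurable, so $\|f'\|_{L^2}^2=\langle f,f'\rangle=\langle f^{\mK},f'\rangle$. Now apply \eqref{eq:L1}.
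\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:color}(i)]
For a color class $C$, put $f_\ell=T^{P_\ell(0)}1_C$ and
\[
\Lambda^C(f)=\Lambda_\bD(f,f_1^{\mK},\dots,f_k^{\mK}).
\]
We first find $C$ with $\Lambda^C(1_C)>0$. By the pigeonhole principle, there are a set $E\in\mK$ of positive measure, a set $\mathcal S$ of colors, and $\eta>0$ such that, on $E$, we have $1_C^{\mK}\ge\eta$ for $C\in\mathcal S$ and $1_C^{\mK}=0$ for $C\notin\mathcal S$. Then $\sum_{C\in\mathcal S}1_C\ge1_E$ almost everywhere.

The entries of $\bD$ are linearly independent. Applying Theorem \ref{thm:equi} to characters shows that, on $\mK$-measurable functions, $\Lambda_\bD$ is the product of the integrals. Hence
\[
\sum_{C\in\mathcal S}\Lambda^C(1_C)\ge\eta^k\mu(E)^{k+1}>0 .
\]
Fix a color $C$ whose term is positive.

Suppose that $U\subseteq C$ and $\Lambda^C(1_U)>0$. Put $U^b=U\cap\bigcap_\ell(C-P_\ell(b))$. The functional $\Lambda^C$ is integration against a bounded density with respect to $\mu$. Arguing as after \eqref{eq:J}, and then using Lemma \ref{lem:kron}, we obtain
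\begin{align*}
\M_b\,1_U(b)\Lambda^C(1_{U^b})&=\Lambda_\bR\bigl(1_U,1_U,(f_\ell^{\mK}),(f_\ell)\bigr)\\
&=\Lambda_\bR\bigl(1_U,1_U,(f_\ell^{\mK}),(f_\ell^{\mK})\bigr).
\end{align*}
The substitution $b=y$ turns the last expression into one that is at least $\Lambda^C(1_U)^2$. By Theorem \ref{thm:removal}, the mean on the left is positive. So infinitely many $b\in U$ satisfy $\Lambda^C(1_{U^b})>0$. Iterating from $U=C$ produces the sequence.
\end{proof}

\subsection{Linear polynomials}

\begin{proof}[Proof of Theorem \ref{thm:color}(ii)]
The case $P=0$ is trivial. If $P=d\ne0$, coloring $q$ by the parity of $\lfloor q/d\rfloor$ separates $b_j$ from $d+b_j$.

If $c\ne0$, the substitution $b_n=b_n'-d/c$ turns the configuration into a translate of $\{b_i',cb_i'+b_j'\}$ by $-d/c$. We may therefore assume $d=0$. For $c=1$, use Hindman's theorem \cite{hindman}. For $c=-1$, give each pair of natural numbers the color of its positive difference. Ramsey's theorem gives a homogeneous set $n_0<n_1<\cdots$, and we put $b_i=n_i-n_0$.

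Now let $c=m/n\notin\{0,1,-1\}$ with $m,n\in\Z$. Let $\langle z\rangle\in(-\frac12,\frac12]$ be the representative of $z$ modulo $1$. Fix an irrational $\beta$, and put $\theta(q)=\langle m\beta q\rangle$ and $\eps=1/(2|m|+2|n|)$. Color $q$ by the following data:
\begin{itemize}
\item the arc containing $\beta q$ modulo $1$, in a finite partition of the circle into arcs of length less than $\eps$;
\item the sign of $\theta(q)$ and, if $q\ne0$, the residue of $\lfloor\delta^{-1}\log|\theta(q)|\rfloor$ modulo $K$.
\end{itemize}
Neither $c$ nor $c+1$ equals $0$ or $1$. We can thus take $\delta$ small and then $K$ large so that $\theta(q')/\theta(q)$ avoids a fixed neighborhood of $\{c,c+1\}$ whenever $q,q'\ne0$ have the same color.

Suppose that $\{b_i,cb_i+b_j:i<j\}$ is monochromatic. It does not contain $0$, which has its own color. The first datum shows that $\eps_i=\langle c\beta b_i\rangle$ satisfies $0<|\eps_i|<\eps$. Hence $\theta(b_i)=n\eps_i$ and $\theta(cb_i+b_j)=m\eps_i+n\eps_j$, so
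\[
\theta(cb_i+b_j)/\theta(b_i)=c+\eps_j/\eps_i .
\]
Pass to a subsequence along which $\eps_i$ converges. The displayed quotient comes arbitrarily close to $c$ if the limit is zero, and to $c+1$ otherwise. This is a contradiction.
\end{proof}

\section{Equidistribution and the inverse theorem}\label{sec:inputs}

We use the following standard facts about unipotent groups; see \cite{pr,rag}. Compact open subgroups $K\le G(\A_f)$ form a neighborhood basis of the identity. For each of them, $G(\A)=K\,G(\R)\,G(\Q)$. The group $\Gamma=K\cap G(\Q)$ is dense in $K$ and is a lattice in $G(\R)$, and $K\backslash[G]=G(\R)/\Gamma$. Every nilmanifold of a connected, simply connected group is a $G(\R)$-equivariant quotient of a space of this form.

Let $(\fg_j)$ be the lower central series, with $\fg_0=\fg_1=\fg$. For $n,d\ge1$, the space
\begin{equation}\label{eq:polyalg}
\tilde\fg=\bigoplus_{\mathbf j\in\Z_{\ge0}^n}\bx^{\mathbf j}\,\fg_{\lceil|\mathbf j|/d\rceil}
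\end{equation}
is a finite-dimensional nilpotent Lie algebra. It is closed under translations of $\bx$ and contains the $\fg$-valued polynomials of degree at most $d$. Elements of $\tilde G(\R)$ are polynomial sequences for the filtration $(\fg_{\lceil j/d\rceil})_j$.

\subsection{Equidistribution}

We need the following consequence of the Green--Tao theorem \cite[Theorem 8.6 and erratum]{gt}. Fix a filtered nilmanifold $G(\R)/\Gamma$, a Lipschitz function $F$ on it, an integer $n$, and $\delta>0$. Then there are a constant $C$ and a finite set $\mathcal H$ of nontrivial horizontal characters with this property: if the average of $F$ along a polynomial sequence $h$ over $[N]^n$ differs from $\int F$ by more than $\delta$, then some $\eta\in\mathcal H$ satisfies
\begin{equation}\label{eq:GT}
\|\partial^{\mathbf j}(\eta\circ h)(0)\|_{\R/\Z}\le CN^{-|\mathbf j|}\qquad\text{for all }\mathbf j\ne0 .
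\end{equation}
Here $[N]=\{1,\dots,N\}$, and $\partial^{\mathbf j}$ is the iterated difference operator.

\begin{proof}[Proof of Theorem \ref{thm:equi}]
It suffices to consider a $K$-invariant function $F$ that is Lipschitz on $G(\R)/\Gamma$. Fix $\delta>0$ and use \eqref{eq:polyalg} with $d\ge\deg g$. We regard each $\eta\in\mathcal H$ as a homomorphism $\fg\to\Q$ with $\eta(\Gamma)\subseteq\Z$, so that $\eta(K)\subseteq\hat\Z$.

Let $e_\Q$ be the character of $\A$ that is trivial on $\Q+\hat\Z$ and equals $e^{2\pi ix}$ on $\R$. For $\eta\in\mathcal H$, choose a monomial $\bx^{\mathbf j}$ of largest degree whose coefficient $a$ in $\eta\circ g$ lies outside $\Q$. By hypothesis $\mathbf j\ne0$. The character $q\mapsto e_\Q(qa)$ is nontrivial. Hence a sufficiently divisible integer $M$ satisfies
\begin{equation}\label{eq:phase}
e_\Q(\mathbf j!\,aM^{-|\mathbf j|})\ne1
\end{equation}
for every $\eta\in\mathcal H$, with its associated $\mathbf j$ and $a$.

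By compactness of $M^{-1}\hat\Z^n$, there is a compact open subgroup $\tilde K\le\tilde G(\A_f)$ whose elements map $M^{-1}\Z^n$ into $K$. Given $\mathbf u\in\Q^n$, write $g(\mathbf u+\cdot)=\kappa h\gamma$ with $\kappa\in\tilde K$, $h\in\tilde G(\R)$, and $\gamma\in\tilde G(\Q)$. For $\mathbf v\in M^{-1}\Z^n$ we then have
\[
F(g(\mathbf u+\mathbf v))=F(h(\mathbf v)\Gamma),\qquad e_\Q\bigl(\eta(g(\mathbf u+\mathbf v))\bigr)=e^{2\pi i\eta(h(\mathbf v))}.
\]
Thus the $\mathbf j$th difference of $\eta\circ h(\cdot/M)$ has the phase \eqref{eq:phase}, whatever $\mathbf u$ is. For large $N$, this rules out \eqref{eq:GT} for all $\mathbf u$ and $\eta$.

So the average of $F\circ g$ over every translate of the finite set $M^{-1}[N]^n$ is within $\delta$ of $\int F$. The same then holds asymptotically along every F{\o}lner sequence.
\end{proof}

\subsection{The inverse theorem}

The Green--Tao--Ziegler theorem \cite{gtz} gives the following statement, after taking the product of the finitely many nilmanifolds that occur in it. For $s\ge1$ and $\delta>0$, there are $c,C>0$ and a nilmanifold $G(\R)/\Gamma$ such that, whenever $|f|\le1$ and $\|f\|_{U^{s+1}[N]}\ge\delta$, we have
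\[
\bigl|\E_{n\in[N]}f(n)\overline{F(a^nz\Gamma)}\bigr|\ge c
\]
for some $a,z\in G(\R)$ and some $C$-Lipschitz $F$ bounded by $1$.

This gives local correlations, and ergodicity will make them global. For related arguments in $\Z$, see \cite{hk_unif,fra}. Take $n=d=1$ in \eqref{eq:polyalg}. Let $\Q$ act on $Y=[\tilde G]$ by $S^qw=w(\cdot+q)$. For $w\in Y$, let $\pi_w:\Omega\to Y$ be the continuous extension of $q\mapsto S^qw$.

\begin{lemma}\label{lem:graph}
Every ergodic invariant measure on $\Omega\times Y$ is carried by the graph of some $\pi_w$.
\end{lemma}

\begin{proof}
We have $S^q=\exp(qD)$, where $D=d/dx$ is a nilpotent derivation of $\tilde\fg$. We prove the lemma for every nilpotent Lie algebra with a nilpotent derivation, by induction on the dimension.

The derivation preserves the center, so it annihilates a central line. This line gives a free action of $\A/\Q$ on $Y$ that commutes with $S$. The quotient $Y'$ is a space of the same kind and of smaller dimension. By induction, the projection of our measure to $\Omega\times Y'$ is carried by the graph of some $\pi_{w'}$. Lift $w'$ to $w_1\in Y$.

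For $(\xi,w)$ above this graph, write $w=\zeta(\xi,w)\cdot\pi_{w_1}(\xi)$ with $\zeta(\xi,w)\in\A/\Q$. The function $\zeta$ is continuous and invariant, so it equals a constant $\zeta_0$ almost everywhere. The point $\zeta_0\cdot w_1$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Fix $s\ge1$ and $\delta>0$. We show that there is $c'=c'(s,\delta)>0$ such that, if $|f|\le1$ and $\sn f{s+1}>\delta$, then $|\int f\overline\phi\,d\mu|\ge c'$ for some nilsequence $\phi$ bounded by $1$. Since $c'$ does not depend on $f$, it suffices by approximation to treat continuous $f$.

\emph{Step 1: local correlation.} Put $\Delta_{h,h'}f=T^hf\cdot\overline{T^{h'}f}$. For every nonempty finite $H\subseteq\Q$ and every $r\ge1$,
\begin{equation}\label{eq:box}
\sn fr^{2^r}\le\int\E_{\mathbf h,\mathbf h'\in H^r}\,\Delta_{h_1,h_1'}\cdots\Delta_{h_r,h_r'}f\,d\mu .
\end{equation}
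For $r=1$, this holds because $f$ and $\E_{h\in H}T^hf$ have the same invariant projection. To pass from $r$ to $r+1$, apply \eqref{eq:box} to $\Delta_qf$, average over $q$, and use the case $r=1$ again.

Take $r=s+1$ and $H=M^{-1}[N]$. The integrand in \eqref{eq:box} takes values in $[0,1]$, so it is at least $\delta'=\delta^{2^{s+1}}/2$ on a set of $u\in\Q$ of mean at least $\delta'$. Let $u$ be in this set. Put $N'=(s+1)N$ and $f_u(n)=f(u+n/M)$ for $n\in[N']$. Fixing a suitable $\mathbf h'$ gives
\[
\Bigl|\E_{\mathbf n\in[N]^{s+1}}f_u(n_1+\dots+n_{s+1})\prod_{i=1}^{s+1}\psi_i(\mathbf n)\Bigr|\ge\delta',
\]
where $\psi_i$ is bounded by $1$ and does not depend on $n_i$. Embed $[N']$ in $\Z/2^{s+2}N'\Z$, absorb the cutoffs $1_{[N]}(n_i)$ into the $\psi_j$, and apply Cauchy--Schwarz $s+1$ times. This gives $\|f_u\|_{U^{s+1}[N']}\gg_s\delta'$.

By \cite{gtz}, there are $a_u,z_u,F_u$ with
\[
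\operatorname{Re}\E_{n\in[N']}f_u(n)\overline{F_u(a_u^nz_u\Gamma)}\ge c .
\]
The nilmanifold and the constants $c,C$ depend only on $s$ and $\delta$. For the remaining $u$, put $F_u=0$ and choose $a_u,z_u$ arbitrarily. All the $F_u$ lift to a fixed compact set $\mathcal C\subseteq C([G])$ of functions bounded by $1$. The polynomial $q\mapsto a_u^{Mq}z_u$ lies in $\tilde G(\R)$, and so defines a point $w_u\in Y$.

\emph{Step 2: passing to a joining.} Define a probability measure on $\Omega\times Y\times\mathcal C$ by
\[
\Xi\longmapsto\M_u\,\E_{n\in[N']}\,\Xi\bigl(u+n/M,\ S^{n/M}w_u,\ F_u\bigr).
\]
Its first marginal is $\mu$. The continuous function $\Xi_0(\xi,w,F)=\operatorname{Re}f(\xi)\overline{F(w(0))}$ has integral at least $c'=c\delta'$. Take $M=j!$ and $N=jM$, and let $j\to\infty$. Any weak$^*$ limit point is invariant under $T\times S\times\mathrm{id}$ and retains both properties.

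Since $\mu$ is extreme, the invariant measures with first marginal $\mu$ form a closed face of the set of all invariant probability measures. The integral of $\Xi_0$ attains its maximum on this face at an extreme point, which is ergodic. For this measure the third coordinate is almost surely a fixed $F$. By Lemma \ref{lem:graph}, the second is almost surely $\pi_w(\xi)$ for a fixed $w$. The nilsequence $\phi(q)=F(w(q))$ therefore satisfies $\operatorname{Re}\int f\overline\phi\,d\mu\ge c'$.
\end{proof}

\section{Counterexamples}\label{sec:examples}

\subsection{Necessity in Theorem \ref{thm:class}}

Suppose that $\{F_1,\dots,F_k\}$ is good.

\emph{Condition (a).} Enumerate the polynomials in $\Q[x]$ of degree at least $2$ as $Q_1,Q_2,\dots$. Enumerate the affine maps of $\Q$ with slope outside $\{0,1\}$ as $L_1,L_2,\dots$. Fix a F{\o}lner sequence $\Phi$. We choose translates $B_n=u_n+\Phi_n$ successively so that $B_n$ is disjoint from $Q_r(\Q)$ and from $L_r^{\pm1}(B_1\cup\dots\cup B_n)$ for all $r\le n$.

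The second requirement excludes finitely many $u_n$. The first excludes $O_n(H)$ rationals of height at most $H$, because the height of $Q_r(q)$ is at least a constant times the square of the height of $q$. There are $\gg H^2$ rationals of height at most $H$, so the choice is possible.

The set $A=\bigcup_nB_n$ has $d^*(A)=1$. Each $A\cap Q_r(\Q)$ and each $A\cap L_r^{-1}(A)$ is finite. Choose $t$ and $(b_n)$ for this $A$. For all large $i$, the polynomial $t+F_\ell(b_i,y)$ has the same degree in $y$ as $F_\ell$, and it takes infinitely many values in $A$. Thus $F_\ell=P_\ell(x)+c_\ell(x)y$.

For large $i$ and $i'$, the affine map sending $t+F_\ell(b_i,y)$ to $t+F_{\ell'}(b_{i'},y)$ carries infinitely many points of $A$ into $A$. Its slope is therefore $1$, so $c_\ell(b_i)=c_{\ell'}(b_{i'})$. Hence all the $c_\ell$ equal the same nonzero constant.

\emph{Condition (b).} If $F_\ell(x,x)$ is constant, then $F_\ell=c(y-x)+d$. By \cite[Theorem 10.2]{ack}, there is a set of positive density containing no translate of an infinite difference set $\{b_j-b_i:i<j\}$. So this cannot happen.

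\emph{Condition (c).} Suppose that $\sum_\ell\phi_\ell(F_\ell)=0$, but $\kappa=\sum_\ell\phi_\ell(u_0)\ne0$ for some $u_0\in\Q$. Let
\[
A=\Bigl\{q\in\Q:\Bigl\|\frac{\phi_\ell(q)-\phi_\ell(u_0)}{2\kappa}\Bigr\|_{\R/\Z}<\frac1{2k}\text{ for all }\ell\Bigr\}.
\]
There is a nonnegative nilsequence that vanishes outside $A$ and is positive at $u_0$. Hence $d^*(A)>0$. If all the numbers $t+F_\ell(b_1,b_2)=F_\ell(b_1,b_2+t/c)$ were in $A$, summing over $\ell$ would give $\|1/2\|_{\R/\Z}<1/2$. This completes the proof of Theorem \ref{thm:class}. \qed

\subsection{A Rudin--Shapiro obstruction}

The example uses the way in which the Rudin--Shapiro sequence changes when binary digits are complemented. We delete a small set, in the manner of Straus's example \cite[Section 10]{ack}, to prevent long carries.

\begin{proof}[Proof of Theorem \ref{thm:RS}]
For real $x$ and $n\ge0$, let $v_n(x)=\lfloor2^{-n}x\rfloor\bmod2$. Working modulo $2$, put
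\[
\psi_L(x)=\sum_{0\le n<L}v_n(x)v_{n+1}(x),\qquad\psi(x)=\sum_{n\ge0}v_n(x)v_{n+1}(x)\quad(x>0).
\]
Let $r_n=2^n/(100(n+1)^2)$. Consider the F{\o}lner sets $\Phi_N=[2^N,2^{N+1})\cap\frac1{N!}\Z$ for $N\ge3$. Call $q\in\Phi_N$ \emph{regular} if $\dist(q,2^n\Z)\ge r_n$ for all $0\le n\le N$.

The proportion of irregular points in $\Phi_N$ is at most $\sum_n2^{-n}(2r_n+1/N!)<1/2$. In $\Phi_N\cap(\Z+\frac12)$ it is at most $\sum_n4r_n2^{-n}<1/2$. Let $A_e$ be the set of regular points with $\psi=e$. One of $A_0,A_1$ has positive upper density along $\Phi$. One of the sets $(A_e-\frac12)\cap\N$ has positive upper density in $\N$. It suffices to show that neither $A_e$ contains a translate of the configuration.

Suppose that $A=A_e$ contains its translate by $t$. Discarding $b_1$, we may assume that $t+b_k$, $t+b_k-2b_j$, and $t+b_k-2b_j+2b_i$ lie in $A$ for all $k$, all $j<k$, and all $i<j<k$, respectively. Only finitely many elements of $A$ lie below any given bound, so $b_k\to+\infty$.

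Pass to a subsequence so that $b_k\to w$ in the compact group $Z=\varprojlim\R/2^n\Z$. The functions $v_n$ and $\dist(\cdot,2^n\Z)$ are defined on $Z$. Let $D$ be the closed set of $z\in Z$ with $\dist(z,2^n\Z)\ge r_n$ for every $n$. Each $v_n$ is continuous at every point of $D$.

Put $z_\pm=t\pm w$. Letting $k\to\infty$ and then $j\to\infty$ in the configuration shows that, for every $i$, the four points
\[
z_+,\qquad z_-,\qquad y_+=z_-+2b_i,\qquad y_-=z_+-2b_i
\]
belong to $D$. Fix $J$ with $r_J>2|t|$. If $z\in D$ and $z+z'=2t$, then $v_n(z')=v_n(z)+1$ for every $n\ge J$. Consequently, for $L>J$,
\begin{equation}\label{eq:RS}
\sum_{J\le n<L}\bigl(v_n(z)v_{n+1}(z)+v_n(z')v_{n+1}(z')\bigr)=v_J(z)+v_L(z)+L-J .
\end{equation}
This applies to both pairs $(z_+,z_-)$ and $(y_-,y_+)$.

As $i\to\infty$, we have $y_\pm\to z_\pm$. Fix $i$ so large that $v_n(y_\pm)=v_n(z_\pm)$ for all $n\le J$. Then fix $L>J$ with $r_L>2|b_i|$, so that $v_L(y_-)=v_L(z_+)$.

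If $q\ge2^L$ and $q\pm2b_i$ both lie in $A$, then they have the same digits in positions $L$ and above. They also have the same value of $\psi$, and hence of $\psi_L$. Apply this to the pair $t+b_k$, $t+b_k-2b_i$ and to the pair $t+b_k-2b_j$, $t+b_k-2b_j+2b_i$. In the limit we obtain
\[
\psi_L(z_+)+\psi_L(y_-)+\psi_L(z_-)+\psi_L(y_+)=0 .
\]
On the other hand, the terms with $n<J$ in this sum cancel, by the choice of $i$. By \eqref{eq:RS}, the remaining terms add up to
\[
v_J(z_+)+v_L(z_+)+v_J(y_-)+v_L(y_-)=v_J(z_+)+v_J(z_-)=1 .
\]
This is a contradiction.
\end{proof}

\section{Open questions}\label{sec:open}

We have not classified the good families in three or more variables, and Theorem \ref{thm:RS} shows that any classification must account for a new kind of obstruction. Our proof also needs linear tails, since these provide the measure-preserving action in \eqref{eq:J}.

\begin{question}
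Does every $A\subseteq\Q$ with $d^*(A)>0$ contain a translate of an infinite set $\{b_k,\ b_j^2+b_k,\ b_i^2+b_j^2+b_k:i<j<k\}$?
\end{question}

For colorings, linearly dependent families remain open.

\begin{question}
For which finite families $P_1,\dots,P_k$ does the conclusion of Theorem \ref{thm:color}(i) hold? In particular, does it hold for $P_\ell(x)=\ell x^2$, for every $k$?
\end{question}

\begin{thebibliography}{99}

\bibitem{counterexample} E. Ackelsberg, \emph{Counterexamples to generalizations of the Erd\H{o}s $B+B+t$ problem}, arXiv:2404.17383.

\bibitem{ack} E. Ackelsberg, \emph{Infinite polynomial patterns in large subsets of the rational numbers}, arXiv:2506.19667.

\bibitem{ajs} E. Ackelsberg, A. Jamneshan, and O. Shalom, \emph{Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups}, arXiv:2611.09333.

\bibitem{pet} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

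\bibitem{bl} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem{bll} V. Bergelson, A. Leibman, and E. Lesigne, \emph{Intersective polynomials and the polynomial Szemer\'edi theorem}, Adv. Math. 219 (2008), 369--388.

\bibitem{btz} V. Bergelson, T. Tao, and T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\mathbb F_p^\infty$}, Geom. Funct. Anal. 19 (2010), 1539--1596.

\bibitem{witness} M. Di Nasso, L. Luperi Baglini, M. Mamino, R. Mennuni, and M. Ragosta, \emph{Ramsey's witnesses}, arXiv:2503.09246.

\bibitem{fra} N. Frantzikinakis, \emph{Ergodicity of the Liouville system implies the Chowla conjecture}, Discrete Anal. 2017, Paper No. 19.

\bibitem{fk} N. Frantzikinakis and B. Kra, \emph{Polynomial averages converge to the product of integrals}, Israel J. Math. 148 (2005), 267--276.

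\bibitem{gt} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540; erratum, 179 (2014), 1175--1183.

\bibitem{gtz} B. Green, T. Tao, and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{hernandez} F. Hern\'andez, \emph{Infinite linear patterns in sets of positive density}, arXiv:2505.15458.

\bibitem{hindman} N. Hindman, \emph{Finite sums from sequences within cells of a partition of $N$}, J. Combin. Theory Ser. A 17 (1974), 1--11.

\bibitem{hk} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

\bibitem{hk_unif} B. Host and B. Kra, \emph{Uniformity seminorms on $\ell^\infty$ and applications}, J. Anal. Math. 108 (2009), 219--276.

\bibitem{kmrr_survey} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{Problems on infinite sumset configurations in the integers and beyond}, Bull. Amer. Math. Soc. 62 (2025), 537--574.

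\bibitem{kmrr_FS} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{The density finite sums theorem}, Invent. Math. 243 (2026), 1--31.

\bibitem{ksv} D. Kr\'al', O. Serra, and L. Vena, \emph{A removal lemma for systems of linear equations over finite fields}, Israel J. Math. 187 (2012), 193--207.

\bibitem{kuca} B. Kuca, \emph{On several notions of complexity of polynomial progressions}, arXiv:2104.07339.

\bibitem{ls} S. Li and Y. Su, \emph{Solutions to several problems on infinite sumset configurations}, arXiv:2610.39637.

\bibitem{mrr} J. Moreira, F. K. Richter, and D. Robertson, \emph{A proof of a sumset conjecture of Erd\H{o}s}, Ann. of Math. 189 (2019), 605--652.

\bibitem{pr} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\end{thebibliography}

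\end{document}
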